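\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\prk}{prk}
\allowdisplaybreaks

\title{Sharp equidistribution of permanents over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a uniformly random $n\times n$ matrix over a fixed finite field $\F_q$ of odd characteristic. Sun, Yang and Zeng recently showed that the distribution of $\per(A)$ is within $O(\log n/n)$ of uniform. We prove that the true distance has order $nq^{-n}$. We also prove that $\per(A)$ is asymptotically uniform, with exponentially small error, for every non-degenerate distribution of the entries.
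\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The \emph{permanent} of an $n\times n$ matrix $A=(a_{i,j})$ is the unsigned counterpart of its determinant:
\[
\per(A)=\sum_{\pi\in S_n}\prod_{i=1}^n a_{i,\pi(i)}.
\]
Suppose that $A$ is uniformly random in $\F_q^{n\times n}$. Counting bases of $\F_q^n$ shows that $\Pr[\det(A)=0]$ tends to $1-\prod_{i\ge1}(1-q^{-i})>1/q$ as $n\to\infty$, so the determinant stays biased towards zero. In characteristic 2 the permanent is the same polynomial, but in odd characteristic it behaves quite differently. All its nonzero values are equally likely, and zero is at least as likely as any of them. Hence the total variation distance between $\per(A)$ and the uniform distribution is exactly $\Pr[\per(A)=0]-1/q$.

Ghasemi, Gross and Kopparty~\cite{GGK} conjectured that this distance tends to zero for every fixed odd $q$, in line with computations of Scheinerman~\cite{Sch} for $q=3$. Hunter, Kwan and Sauermann~\cite{HKS} proved that it is $O(q^{-3})$ for $n\ge3$, and that in the limit it is strictly smaller than the corresponding distance for the determinant (for fixed $n$, a strict inequality was known from work of Budrevich and Guterman~\cite{BG}). The conjecture was then proved by Sun, Yang and Zeng~\cite{SYZ}. Their bound of $O(\log n/n)$, which is uniform in $q$, appears to be the best one known for fixed $q$. In a different direction, Xie~\cite{Xie} computed the dimensions of the varieties defined by subpermanents. This yields a bound of $O_n(q^{-n})$ when $n$ is fixed and $q\to\infty$, but it does not control the implied constant well enough to say anything when $q$ is fixed.

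Our main theorem determines the order of magnitude of the distance for every fixed odd $q$. It also gives an exponential bound that is uniform in $q$.

\begin{theorem}\label{thm:main}
Let $q$ be an odd prime power and let $A\in\F_q^{n\times n}$ be uniformly random. There is an absolute constant $c>0$ such that, for all $n\ge1$,
\begin{equation}\label{eq:exponential}
0\le \Pr[\per(A)=0]-\frac1q\le q^{-cn}.
\end{equation}
Moreover, there is a constant $C_q$, depending only on $q$, such that as $n\to\infty$ we have
\begin{equation}\label{eq:sharp}
\Big(2-\frac2q-o(1)\Big)\frac n{q^n}\le \Pr[\per(A)=0]-\frac1q\le C_q\,\frac n{q^n}.
\end{equation}
\end{theorem}

The lower bound in \eqref{eq:sharp} comes from zero rows and zero columns. So, up to a constant factor, these account for all of the bias of the permanent. We expect the constant in the lower bound to be the correct one, but we do not prove this.

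\subsection{Rectangular matrices}
For $k\le n$, call a $k\times n$ matrix \emph{null} if all its $k\times k$ submatrices have permanent zero, and let $N(k,n)$ be the probability that a uniformly random matrix in $\F_q^{k\times n}$ is null. The main theorem of Ghasemi, Gross and Kopparty~\cite[Theorem~2.1]{GGK} states that, for fixed odd $q$,
\begin{equation}\label{eq:GGK}
N(k,n)=kq^{-n}+O(q^{-1.1n})\qquad\text{whenever }k\le0.1\sqrt n.
\end{equation}
Thus almost every null matrix in this range has a zero row. They raised the problem of extending the range of $k$. The proof of Theorem~\ref{thm:main} gives the asymptotics of $N(k,n)$ almost up to the square case.

\begin{theorem}\label{thm:rect}
Fix an odd prime power $q$. As $n\to\infty$ we have $N(k,n)=(1+o(1))kq^{-n}$, uniformly over $1\le k\le n-2$.
\end{theorem}

This range is best possible, since we will see that $N(n-1,n)\ge(2-o(1))nq^{-n}$.

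\subsection{General distributions}
The limiting singularity probability of a random matrix over $\F_q$ is known to be insensitive to the entry distribution. This is due to Charlap, Rees and Robbins~\cite{CRR} for prime fields, and to Kahn and Koml\'os~\cite{KK} in general, under condition (a) below. For the permanent, Hunter, Kwan and Sauermann~\cite[Theorem~1.4]{HKS} showed that with any non-constant entry distribution on a field of odd prime order $p$, each value has probability $1/p+O(p^{-3})$ for large $n$. The results of \cite{SYZ} concern only uniform entries. We show that the limit is always exactly uniform.

\begin{theorem}\label{thm:general}
Let $\mu$ be a probability distribution on a ring $R$, with at least two points in its support. Suppose that either
\begin{itemize}
\item[(a)] $R=\F_q$ with $q$ odd, and $\mu$ is not supported on a set $a\mathbb K+b$, where $a,b\in\F_q$ and $\mathbb K$ is a proper subfield; or
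\item[(b)] $R=\mathbb Z/m\mathbb Z$ with $m$ odd, and $\mu$ is not supported on a single residue class modulo any prime divisor of $m$.
\end{itemize}
Then there is $c_\mu>0$ such that the following holds for all sufficiently large $n$. If the entries of $A\in R^{n\times n}$ are independent samples from $\mu$, then
\[
\bigg|\Pr[\per(A)=z]-\frac1{|R|}\bigg|\le e^{-c_\mu n}\qquad\text{for every }z\in R.
\]
\end{theorem}

Case (a) settles the setting singled out in a remark in \cite[Section~1.1]{HKS}, where even a comparison with the determinant was left open. Case (b) shows, for instance, that the permanent of a random sign matrix and the number of perfect matchings in a uniformly random balanced bipartite graph are asymptotically equidistributed modulo every odd number.

\subsection{Overview of the paper and proofs}
In Section~\ref{sec:exp} we prove \eqref{eq:exponential}. As in \cite{SYZ}, we encode permanents as products of linear forms and iterate a two-term recurrence, whose gain comes from the fact that the square of a linear form is usually nonzero. The recurrence in \cite{SYZ} is proved by counting collisions among $n$ coordinates, which causes an error of order $1/n$. We instead erase all but two entries of a column, an operation that can only make the relevant event more likely. The error is then exponentially small. This step can be viewed as a counting counterpart of the passage to highest-degree terms in Xie's dimension argument~\cite{Xie}.

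In Section~\ref{sec:sharp} we prove \eqref{eq:sharp} and Theorem~\ref{thm:rect}. A Gauss sum reduces the problem to matrices with two more columns than rows. For these, we show that the probability of being null without a zero row can be bounded in terms of the same probability for wider matrices. We then show that widening a matrix decreases this probability by much more than was lost in the comparison.

In Section~\ref{sec:general} we deduce Theorem~\ref{thm:general} from Section~\ref{sec:exp} by a Fourier comparison. For this purpose, Section~\ref{sec:exp} allows the entries to have extra mass at zero.

\section{Proof of the exponential bound}\label{sec:exp}
Throughout the paper $q$ is odd, and $[n]=\{1,\dots,n\}$. Following \cite{SYZ}, we work in the commutative algebra $\F_q[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2)$. The monomials $x_J=\prod_{j\in J}x_j$, for $J\subseteq[n]$, form a basis, and we write $[x_J]g$ for the coefficient of $x_J$ in $g$. We identify a vector $y\in\F_q^n$ with the linear form $\sum_jy_jx_j$. Expanding a product gives the following.

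\begin{fact}\label{fact:product}
Let $\ell_1,\dots,\ell_k$ be the rows of a $k\times n$ matrix, and let $|J|=k$. Then $[x_J](\ell_1\cdots\ell_k)$ is the permanent of the submatrix with column set $J$. In particular, the matrix is null if and only if $\ell_1\cdots\ell_k=0$.
\end{fact}

Write $b_n=N(n-1,n)$, with $b_1=0$. If the first $n-1$ rows of a uniformly random $A\in\F_q^{n\times n}$ form a null matrix, then $\per(A)=0$. Otherwise $\per(A)$ is a nonzero linear function of the last row. Hence
\begin{equation}\label{eq:mixture}
\Pr[\per(A)=0]=\frac1q+\Big(1-\frac1q\Big)b_n.
\end{equation}

The \emph{permanental rank} $\prk(A)$ is the largest order of a square submatrix with nonzero permanent. So $\prk(A)\le h$ exactly when every product of $h+1$ distinct rows is zero, and appending a row increases the permanental rank by at most one.

\begin{definition}
Let $0<\alpha\le1$. A random vector or matrix over $\F_q$ is \emph{$\alpha$-lazy} if it is generated as follows: each entry is independently declared \emph{active} with probability $\alpha$, active entries receive independent uniform values, and all other entries are zero. For $h\ge0$ and $u,v\ge1$, let $Z_{u,v}(h)$ be the probability that an $\alpha$-lazy $(h+u)\times(h+v)$ matrix has permanental rank at most $h$.
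\end{definition}

Let $\rho=1-\alpha(1-1/q)$ be the largest point probability of an entry. Note that $Z_{u,v}(h)$ is nonincreasing in $u$ and $v$, and that $b_n=Z_{1,2}(n-2)$ when $\alpha=1$. We begin with a crude estimate, which extends the row-exposure argument of \cite[Lemma~2.3]{HKS}.

\begin{lemma}\label{lem:crude}
We have $Z_{u,v}(h)\le\big(\rho^v/(1-\rho)\big)^u$.
\end{lemma}
\begin{proof}
Expose the rows in order, and say that a row \emph{fails} if it does not increase the permanental rank. Suppose the current permanental rank is $j$, and choose a product $g$ of $j$ exposed rows and a set $J$ with $[x_J]g\ne0$. If $y$ is the next row and $i\notin J$, then $[x_{J\cup\{i\}}](gy)$ equals $y_i\cdot[x_J]g$ plus a function of the entries of $y$ in $J$. So $y$ fails with probability at most $\rho^{h+v-j}$.

If the final permanental rank is at most $h$, there are at least $u$ failures. The ranks $j_1\le\dots\le j_u\le h$ at which the first $u$ failures occur determine their positions (the $i$th is in row $j_i+i$). Summing over these ranks gives $Z_{u,v}(h)\le(\sum_{j=0}^h\rho^{h+v-j})^u$.
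\end{proof}

Say that an event is \emph{multilinear} in vectors $X_1,\dots,X_k$ if, whenever all but one of them are fixed, the values of the remaining vector for which the event holds form a linear subspace or the empty set. For example, the event $\prk(A)\le h$ is multilinear in the rows of $A$, and also in its columns. The next observation is standard; it is closely related to the monotonicity of analytic rank (see \cite{Lov}).

\begin{lemma}\label{lem:restrict}
Consider an event that is multilinear in independent random vectors $X_1,\dots,X_k$. Suppose that $X_i$ is uniform on a translate of a linear subspace $U$. If $X_i$ is replaced by an independent uniform element of a linear subspace $U'\subseteq U$, then the probability of the event does not decrease.
\end{lemma}
\begin{proof}
Condition on the other vectors. For any linear subspace $K$ we have $\Pr[X_i\in K]\le|K\cap U|/|U|\le|K\cap U'|/|U'|$.
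\end{proof}

Odd characteristic enters through the following lemma. Its case $w=2$ is essentially the quadratic estimate used in \cite{SYZ}, and similar equations appear in \cite[Section~2]{Xie}. For $w\ge2$, put
\[
\theta_w=\frac{1+w(q-1)}{q^w}.
\]

\begin{lemma}\label{lem:square}
Let $g$ be homogeneous with $[x_J]g\ne0$, and let $I\subseteq[n]\setminus J$ have size $w\ge2$. If the entries of $y\in\F_q^n$ in $I$ are independent and uniform, and its other entries are fixed, then $\Pr[gy^2=0]\le\theta_w$.
\end{lemma}
\begin{proof}
Write $\lambda=[x_J]g$, and for $a\in I$ let $\beta_a=\sum_{j\in J}y_j\cdot[x_{(J\setminus\{j\})\cup\{a\}}]g$. For distinct $a,b\in I$ we have
\[
[x_{J\cup\{a,b\}}](gy^2)=2(\lambda y_ay_b+\beta_by_a+\beta_ay_b+\gamma_{a,b}),
\]
where $\gamma_{a,b}$ depends only on $g$ and the fixed entries. The variables $z_a=\lambda y_a+\beta_a$ are independent and uniform, and the equation $gy^2=0$ prescribes the value of each product $z_az_b$ with $a\ne b$. If all these values are zero, there are $1+w(q-1)$ solutions. If the value of some $z_az_b$ is nonzero, then $z_a$ is nonzero and determines all the other variables, so there are at most $q-1$ solutions.
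\end{proof}

Lemma~\ref{lem:crude} is only useful when $v$ is large. The following recurrence lets us increase $v$.

\begin{lemma}\label{lem:recurrence}
Let $h\ge2$, $u\ge1$ and $2\le w\le v$, and let $\theta=1-\alpha^{2w}(1-\theta_w)$. Then
\[
Z_{u,v}(h)\le\theta Z_{u,v}(h-1)+(1-\theta)Z_{u,v+1}(h-2)+(h+u)\rho^hZ_{u,v-1}(h).
\]
\end{lemma}
\begin{proof}
Let $k=h+u$ and $n=h+v$. Let $A$ be an $\alpha$-lazy $k\times n$ matrix, with last column $(c_1,\dots,c_k)$. This column has at most one nonzero entry with probability at most $k\rho^{k-1}\le k\rho^h$. Independently, the first $n-1$ columns have permanental rank at most $h$ with probability $Z_{u,v-1}(h)$. This accounts for the last term.

Now condition on a last column with at least two nonzero entries, say $c_1,c_2\ne0$. Given the active positions in the other columns, each row is uniform on a translate of a coordinate subspace. So by Lemma~\ref{lem:restrict}, we may replace $c_3,\dots,c_k$ by zero. The matrix becomes
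\[
A'=\begin{pmatrix}\ell_1&c_1\\ \ell_2&c_2\\ B&0\end{pmatrix},
\]
where $\ell_1,\ell_2,B$ are independent and $\alpha$-lazy. Put $y=c_2\ell_1+c_1\ell_2$, and suppose that $\prk(A')\le h$. Then $\prk(B)\le h-1$, as $c_1\ne0$. Also, for every product $g$ of $h-1$ distinct rows of $B$,
\[
0=g(\ell_1+c_1x_n)(\ell_2+c_2x_n)=g\ell_1\ell_2+gyx_n.
\]
Thus $g\ell_1\ell_2=gy=0$, and therefore also $g\ell_1^2=c_2^{-1}g(\ell_1y-c_1\ell_1\ell_2)=0$.

Condition on an outcome of $B$ with $\prk(B)=h-1$. Let $K\subseteq\F_q^{n-1}$ be the subspace of vectors annihilated by all the products $g$ above, and fix one such product $g\ne0$. We claim that
\begin{equation}\label{eq:gain}
\Pr[y\in K\text{ and }g\ell_1^2=0]\le\theta\Pr[\ell_1\in K].
\end{equation}
Choose $J$ with $[x_J]g\ne0$. There are $v$ indices in $[n-1]\setminus J$; let $I$ consist of $w$ of them. If $\alpha=1$, then $y$ and $\ell_1$ are independent and uniform, so \eqref{eq:gain} follows at once from Lemma~\ref{lem:square}.

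For general $\alpha$, let $S_1,S_2$ be the sets of active positions of $\ell_1,\ell_2$. Let $\pi(S)$ be the probability that a uniform element of the coordinate subspace $\F_q^S$ lies in $K$. By Lemma~\ref{lem:restrict}, $\pi(S)$ is nonincreasing in $S$. Given $S_1$ and $S_2$, the vector $y$ is uniform on $\F_q^{S_1\cup S_2}$, so the event on the left of \eqref{eq:gain} has probability at most $\pi(S_1\cup S_2)$. If $I\subseteq S_1\cap S_2$, then the entries of $\ell_1$ in $I$ remain independent and uniform given $y$ and the other entries of $\ell_1$, so Lemma~\ref{lem:square} improves this bound by a factor $\theta_w$. Thus, given $I\not\subseteq S_2$, the probability is at most $\E\pi(S_1)$. Given $I\subseteq S_2$, it is at most
\[
\E\big[\pi(S_1\cup I)\big(1-(1-\theta_w)\mathbf 1_{I\subseteq S_1}\big)\big]\le\big(1-\alpha^w(1-\theta_w)\big)\E\pi(S_1),
\]
because $S_1\cup I$ is independent of $S_1\cap I$. Since $\Pr[I\subseteq S_2]=\alpha^w$ and $\E\pi(S_1)=\Pr[\ell_1\in K]$, this proves \eqref{eq:gain}.

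Finally we average over $B$. We have $\Pr[\prk(B)\le h-2]=Z_{u,v+1}(h-2)$. Considering the matrix obtained by appending $\ell_1$ to $B$, we also have
\[
\Pr[\prk(B)=h-1\text{ and }\ell_1\in K]=Z_{u,v}(h-1)-Z_{u,v+1}(h-2).
\]
So \eqref{eq:gain} gives $\Pr[\prk(A')\le h]\le\theta Z_{u,v}(h-1)+(1-\theta)Z_{u,v+1}(h-2)$, as required.
\end{proof}

We record three consequences. By \eqref{eq:mixture}, the second of them proves \eqref{eq:exponential}.

\begin{corollary}\label{cor:exp}
The following statements hold.
\begin{itemize}
\item[(i)] For fixed $q$ and $\alpha$, there is $\gamma>0$ such that $Z_{1,2}(n-2)\le e^{-\gamma n}$ for all large $n$.
\item[(ii)] There is an absolute constant $0<c\le1$ such that $b_n\le q^{-cn}$ for all $n\ge1$ and all odd $q$.
\item[(iii)] For fixed $q$ and $\alpha=1$, there is $u$ such that $Z_{u,u}(h)=O(q^{-(1+c/3)h})$.
\end{itemize}
\end{corollary}
\begin{proof}
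Let $m\le h/2$, and apply Lemma~\ref{lem:recurrence} in $m$ rounds, always with the same $w$. The main terms add up to $\sum_j\binom mj\theta^{m-j}(1-\theta)^jZ_{u,v+j}(h-m-j)$, and in each round the error terms have total weight one. By Lemma~\ref{lem:crude},
\begin{equation}\label{eq:iterated}
Z_{u,v}(h)\le\Big(\frac{\rho^v}{1-\rho}\Big)^u\big(\theta+(1-\theta)\rho^u\big)^m+m(h+u)\max_{h-2m\le h'\le h}\rho^{h'}Z_{u,v-1}(h').
\end{equation}
Take $u=1$, $v=w=2$ and $m=\lfloor h/4\rfloor$. As $1-\theta_2=(1-1/q)^2$, we obtain
\[
Z_{1,2}(h)\le\frac{\rho^2}{1-\rho}\big(1-\alpha^2(1-\rho)^3\big)^{\lfloor h/4\rfloor}+h^2\rho^{h/2},
\]
which proves (i).

From now on $\alpha=1$, so $\rho=1/q$. We have $1-(1-1/q)^3\le\min(19/27,3/q)\le q^{-1/4}$. Hence the last display gives $b_n\le q^{-n/20}$ once $n$ exceeds an absolute constant. For smaller $n$, Lemma~\ref{lem:crude} gives $b_n\le1/q$. This proves (ii).

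For (iii), choose $u\ge3$ with $\theta_u+q^{-u}\le q^{-16/c}$, and use \eqref{eq:iterated} with $v=w=u$ and $m=\lfloor ch/8\rfloor$. The first term is $O(q^{-2h})$. In the second term we have $h'\ge(1-c/4)h$ and $Z_{u,u-1}(h')\le b_{h'+2}\le q^{-ch'}$. Since $(1+c)(1-c/4)\ge1+c/2$, this term is $O(h^2q^{-(1+c/2)h})$.
\end{proof}

\section{Proof of the sharp bounds}\label{sec:sharp}
Here $q$ is fixed, implicit constants may depend on $q$, and random matrices are uniform. To obtain sharp estimates we need to treat zero rows separately.

\begin{definition}
Let $N^*(k,n)$ be the probability that a random $k\times n$ matrix is null and has no zero row.
\end{definition}

Thus
\begin{equation}\label{eq:split}
N(k,n)=1-(1-q^{-n})^k+N^*(k,n).
\end{equation}
In particular, \eqref{eq:GGK} gives $N^*(k,n)=O_k(q^{-1.1n})$ for fixed $k$, and this is the only case of \eqref{eq:GGK} that we use. Note also that $N(k,n)\le b_n$ for $k\le n-1$, since a product of rows stays zero when further rows are included.

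The proof has three ingredients. The first passes from matrices with one spare column to matrices with two, losing only a constant factor.

\begin{lemma}\label{lem:two-spare}
For $n\ge3$ we have $q^nb_n=O\big(1+\max_{3\le m\le n}q^mN(m-2,m)\big)$.
\end{lemma}

The second is a version of Lemma~\ref{lem:recurrence} for $N^*$. It needs a separate proof, because erasing entries can create zero rows.

\begin{lemma}\label{lem:one-column}
For $3\le k\le n-2$ we have
\[
N^*(k,n)\le\theta_3N^*(k-1,n-1)+N^*(k-2,n-1)+\frac{b_{n-1}}k+O(q^{-n}).
\]
\end{lemma}

The third says that $N^*$ falls quickly when columns are appended.

\begin{lemma}\label{lem:many-columns}
There is $C=C(q)$ such that for all $n\ge3$ and $t\ge1$ we have
\[
N^*(n-2,n+t)\le Ct^Cq^{-4t}N^*(n-2,n)+O(q^{-n}).
\]
\end{lemma}

These lemmas are proved in Sections~\ref{sec:gauss}, \ref{sec:one-column} and~\ref{sec:many-columns}, respectively. We first deduce the theorems from them.

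\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:rect}]
We have already proved \eqref{eq:exponential}. For the lower bound in \eqref{eq:sharp}, consider a random $(n-1)\times n$ matrix. It is null if a given row is zero. It is also null if a given column is zero and the other columns have permanent zero. By \eqref{eq:mixture}, each of these $2n-1$ events has probability at least $q^{-n}$, and any two of them together force at least $2n-2$ specified entries to vanish. So by Bonferroni's inequality,
\[
b_n\ge(2n-1)q^{-n}-2n^2q^{2-2n}=(2-o(1))nq^{-n}.
\]
The lower bound follows from \eqref{eq:mixture}.

For the upper bounds, define
\[
F(n)=\max_{1\le m\le n}\frac{q^mb_m}m,\qquad W_s(n)=\max_{s<m\le n}q^mN^*(m-s,m)\quad(s\ge2),
\]
where an empty maximum is zero. We will show that $F$ and $W_2$ are bounded. Since $q\theta_3=(3q-2)/q^2\le7/9$, Lemma~\ref{lem:one-column} gives
\[
W_s(n)\le\tfrac79W_s(n)+qW_{s+1}(n)+O_s(1+F(n))
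\]
(the terms with $m\le s+2$, to which the lemma does not apply, are $O_s(1)$). Rearranging and using $9q\le q^3$, we get $W_s(n)\le(q^3/2)W_{s+1}(n)+O_s(1+F(n))$. In the other direction, Lemma~\ref{lem:many-columns} gives $W_{2+t}(n)\le Ct^Cq^{-3t}W_2(n)+O_t(1)$. Therefore
\[
W_2(n)\le(q^3/2)^tW_{2+t}(n)+O_t(1+F(n))\le Ct^C2^{-t}W_2(n)+O_t(1+F(n)).
\]
Fixing $t$ with $Ct^C2^{-t}\le1/2$, we conclude that
\begin{equation}\label{eq:W2}
W_2(n)=O(1+F(n)).
\end{equation}

By Lemma~\ref{lem:two-spare}, \eqref{eq:split} and \eqref{eq:W2}, there is a constant $C'$ such that $q^mb_m\le C'(m+F(m))$ for all $m$. So $q^mb_m/m\le C'+F(n)/2$ whenever $2C'\le m\le n$. The values $m<2C'$ contribute $O(1)$ to $F(n)$. Hence $F(n)\le F(n)/2+O(1)$, that is, $F(n)=O(1)$. By \eqref{eq:mixture}, this proves the upper bound in \eqref{eq:sharp}.

Now \eqref{eq:W2} gives $N^*(n-2,n)=O(q^{-n})$. Appending nonzero rows shows that
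\[
(1-q^{-n})^{n-2-k}N^*(k,n)\le N^*(n-2,n),
\]
so $N^*(k,n)=O(q^{-n})$ uniformly over $k\le n-2$. We also have $N^*(k,n)=o(q^{-n})$ for each fixed $k$. Together these give $N^*(k,n)=o(kq^{-n})$ uniformly over $1\le k\le n-2$, and Theorem~\ref{thm:rect} follows from \eqref{eq:split}.
\end{proof}

\subsection{From one spare column to two}\label{sec:gauss}
We use the matrix of subpermanents considered in \cite[Section~2]{HKS}. Take a random $(n-2)\times n$ matrix, and let $H_n$ be the symmetric $n\times n$ matrix with zero diagonal whose $(i,j)$-entry, for $i\ne j$, is the permanent left after deleting columns $i$ and $j$. Appending two rows $y,z$ produces a square matrix with permanent $y^TH_nz$. Writing $r_n$ for the (ordinary) rank of $H_n$, we have
\[
b_n=\E q^{-r_n},\qquad N(n-2,n)=\Pr[r_n=0].
\]
The idea is to bound $b_n$ in terms of the smaller moments $M_n=\E q^{-3r_n/2}$.

Fix a nontrivial additive character $\chi$ of $\F_q$. For a vector $y\in\F_q^n$ with exactly $w$ nonzero entries, let $b_n(w)=\Pr[H_ny=0]$. By permuting and rescaling columns, this depends only on $n$ and $w$.

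\begin{lemma}\label{lem:gauss}
Let $n\ge4$. Then $b_n(w)$ is nonincreasing in $w$, and we have $b_n(1)=b_{n-1}$ and $b_n(3)\le M_{n-1}$.
\end{lemma}
\begin{proof}
Averaging $\chi(y^TH_nz)$ over $z$ shows that $b_n(w)$ is the expectation of $\chi(\per(A))$, for a random $n\times n$ matrix $A$ with one row fixed to be $y$. By transposition, we may instead fix the last \emph{column} to be $y$.

Condition on all rows except the $i$th. The conditional expectation of $\chi(\per(A))$ is zero unless the coefficients of $a_{i,1},\dots,a_{i,n-1}$ in $\per(A)$ all vanish. In that case it has absolute value 1, and it equals 1 if $y_i=0$. So replacing $y_i$ by zero cannot decrease the expectation, which proves monotonicity. If $y=(0,\dots,0,1)$, then $\per(A)$ is the permanent of a random $(n-1)\times(n-1)$ matrix, and averaging over the last row of that matrix gives $b_n(1)=b_{n-1}$.

Now let $y=(0,\dots,0,1,1,1)$, and let $z_1,z_2,z_3\in\F_q^{n-1}$ be the last three rows of $A$ without their final entries. Let $H_{n-1}$ be defined by the upper left $(n-3)\times(n-1)$ submatrix. Expanding along the last column,
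\[
\per(A)=z_1^TH_{n-1}z_2+z_1^TH_{n-1}z_3+z_2^TH_{n-1}z_3.
\]
Given $H_{n-1}$, this is a quadratic form with matrix
\[
\frac12\begin{pmatrix}0&1&1\\1&0&1\\1&1&0\end{pmatrix}\otimes H_{n-1}.
\]
The $3\times3$ factor is invertible because $q$ is odd (compare \cite[Lemma~2.5]{HKS}), so the form has rank $3r_{n-1}$. For a quadratic form $Q$ of rank $r$, diagonalisation and the evaluation of quadratic Gauss sums give $|\E\chi(Q)|=q^{-r/2}$. Hence $b_n(3)\le M_{n-1}$.
\end{proof}

The gain $q^{-r/2}$ in passing from $q^{-r}$ to $q^{-3r/2}$ is better than $1/q$ when $r\ge3$. Rank 1 cannot occur, since a nonzero entry of $H_n$ lies in an invertible $2\times2$ principal submatrix. The next lemma deals with the borderline case of rank 2.

\begin{lemma}\label{lem:rank-two}
For large $n$ we have $q^{-2}\Pr[r_n=2]\le\frac{25}{26}b_n(4)$.
\end{lemma}
\begin{proof}
Fix an outcome $H=(h_{i,j})$ of $H_n$ with rank 2, and let $v_1,\dots,v_n$ be its columns. We may assume that $h_{1,2}\ne0$, so that $v_1,v_2$ form a basis of the column space $V$. If $v_j=\lambda v_1+\lambda'v_2$, then $h_{1,j}=\lambda'h_{1,2}$ and $h_{2,j}=\lambda h_{1,2}$, so $0=h_{j,j}=2\lambda\lambda'h_{1,2}$. Thus every column is a multiple of $v_1$ or of $v_2$.

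Let $\nu$ be the distribution of $tv_j$, for independent uniform $t\in\F_q\setminus\{0\}$ and $j\in[n]$. For a character $\psi$ of $V$, let $\hat\nu(\psi)=\sum_v\nu(v)\psi(v)$. This is real, since $\nu$ is symmetric. As $\nu$ is supported on at most $2q-1$ points, Parseval's identity gives
\[
\sum_{\psi\ne1}\hat\nu(\psi)^2=q^2\sum_v\nu(v)^2-1\ge\frac{(q-1)^2}{2q-1}.
\]
By the Cauchy--Schwarz inequality, four independent samples $t_1v_{j_1},\dots,t_4v_{j_4}$ sum to zero with probability
\[
q^{-2}\sum_\psi\hat\nu(\psi)^4\ge q^{-2}\bigg(1+\frac{(q-1)^4}{(2q-1)^2(q^2-1)}\bigg)\ge\frac{27}{25}q^{-2}.
\]
The indices $j_1,\dots,j_4$ are distinct with probability at least $1-6/n$. So if $y$ is uniform among vectors with exactly four nonzero entries, then $\Pr[Hy=0]\ge\frac{27}{25}q^{-2}-6/n\ge\frac{26}{25}q^{-2}$ for large $n$. Averaging over $H_n$ gives the result.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two-spare}]
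We have $b_n=\Pr[H_ny=0]$ for an independent uniform vector $y$, and at most $n^2q^2$ vectors have one or two nonzero entries. So Lemma~\ref{lem:gauss} and Corollary~\ref{cor:exp}(ii) give
\begin{equation}\label{eq:b-M}
b_n\le q^{-n}+n^2q^{2-n}b_{n-1}+b_n(3)\le M_{n-1}+O(q^{-n}).
\end{equation}
Considering the cases $r_n=0$, $r_n=2$ and $r_n\ge3$ separately, we see that
\[
M_n\le N(n-2,n)+q^{-3/2}b_n+(q^{-1}-q^{-3/2})\,q^{-2}\Pr[r_n=2].
\]
Now substitute \eqref{eq:b-M}, and use Lemma~\ref{lem:rank-two} together with $b_n(4)\le b_n(3)\le M_{n-1}$. For large $n$ this yields
\[
q^nM_n\le\kappa\,q^{n-1}M_{n-1}+q^nN(n-2,n)+O(1),\qquad\text{where }\kappa=q^{-1/2}+\tfrac{25}{26}(1-q^{-1/2})<1.
\]
Iterating gives $q^nM_n=O(1+\max_{3\le m\le n}q^mN(m-2,m))$, and the lemma follows from \eqref{eq:b-M}.
\end{proof}

\subsection{Appending one column}\label{sec:one-column}
In both remaining proofs we append columns to a matrix $B$. The following observation lets us assume that $B$ has no zero row.

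\begin{lemma}\label{lem:zero-row}
Let $B$ be a random $k\times n$ matrix with $k\le n$, and let $A$ be obtained by appending any number of random columns. The probability that $B$ has a zero row, while $A$ is null and has no zero row, is $O(q^{-n})$.
\end{lemma}
\begin{proof}
Suppose that $A$ is null and that row $i$ is zero in $B$ but has a nonzero entry in a new column. Consider the $k\times k$ submatrices formed by this column and $k-1$ columns of $B$. Expanding along row $i$ shows that $B$ is still null after row $i$ is deleted. So the probability is at most $kq^{-n}b_n$, which is $O(q^{-n})$ by Corollary~\ref{cor:exp}(ii).
\end{proof}

To prove Lemma~\ref{lem:one-column} we adapt the collision counting of \cite[Section~3]{SYZ}. We count collisions only among matrices that are already null, so the error is $b_{n-1}/k$ rather than $1/k$.

\begin{proof}[Proof of Lemma~\ref{lem:one-column}]
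Let $A$ be a random $k\times n$ matrix with last column $(c_1,\dots,c_k)$. Let $B$ consist of the other columns, let $\ell_1,\dots,\ell_k$ be the rows of $B$, and put $f_i=\prod_{j\ne i}\ell_j$. Then $A$ is null if and only if $B$ is null and $\sum_ic_if_i=0$. Let $d$ be the dimension of the span of $f_1,\dots,f_k$, and let $\mc E$ be the event that $B$ is null and has no zero row. By Lemma~\ref{lem:zero-row},
\[
N^*(k,n)\le\E[\mathbf 1_{\mc E}\,q^{-d}]+O(q^{-n}).
\]
The $f_i$ take at most $q^d$ values, so at least $k^2q^{-d}-k$ ordered pairs $i\ne j$ satisfy $f_i=f_j$. By symmetry between the rows, and since $\Pr[\mc E]\le b_{n-1}$,
\[
\E[\mathbf 1_{\mc E}\,q^{-d}]\le\Pr[\mc E\text{ and }f_1=f_2]+\frac{b_{n-1}}k.
\]

Put $g=\ell_3\cdots\ell_k$ and $y=\ell_1-\ell_2$. If $\mc E$ holds and $f_1=f_2$, then $gy=0$ and $g\ell_1^2=g\ell_1\ell_2=0$. The case $g=0$ contributes at most $N^*(k-2,n-1)$, and the case $y=0$ contributes at most $q^{1-n}$. In the remaining case, $y,\ell_3,\dots,\ell_k$ are the rows of a null matrix with no zero row, an event of probability $N^*(k-1,n-1)$. The vector $\ell_1$ is uniform and independent of these rows, and $g\ne0$ has degree $k-2\le(n-1)-3$. So by Lemma~\ref{lem:square}, the conditional probability that $g\ell_1^2=0$ is at most $\theta_3$.
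\end{proof}

\subsection{Appending many columns}\label{sec:many-columns}
Fix $u$ as in Corollary~\ref{cor:exp}(iii), and let $L=q^3+1$ and $D=uL$. Throughout this subsection $k=n-2$.

\begin{definition}
Let $B$ be a $k\times n$ matrix with rows $\ell_1,\dots,\ell_k$, and write $\ell_I=\prod_{i\in I}\ell_i$ for $I\subseteq[k]$. A set $S\subseteq[k]$ of size $u$ is \emph{good} if $\ell_{[k]\setminus S}\ne0$. We say that $B$ is \emph{robust} if it has $L$ pairwise disjoint good sets.
\end{definition}

\begin{lemma}\label{lem:robust}
The probability that a random $k\times n$ matrix has no zero row and is not robust is $O(q^{-n})$.
\end{lemma}
\begin{proof}
We may assume that $n$ is large. If the matrix is not robust, then the union of a maximal family of disjoint good sets has fewer than $D$ elements. So some set $T\subseteq[k]$ of size $D$ meets every good set. There are at most $n^D$ choices for $T$; fix one of them. The probability that $\ell_T=0$ and no row is zero is at most $N^*(D,n)=O(q^{-1.1n})$.

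Now condition on rows in $T$ with $\ell_T\ne0$, and choose $J$ with $[x_J]\ell_T\ne0$. The set $T$ meets every good set exactly when
\[
\ell_T\ell_I=0\qquad\text{for all }I\subseteq[k]\setminus T\text{ with }|I|=k-D-u.
\]
This event is multilinear in the rows outside $T$, so by Lemma~\ref{lem:restrict} we may replace their entries in the columns $J$ by zero. After doing so, $[x_{J\cup J'}](\ell_T\ell_I)=[x_J]\ell_T\cdot[x_{J'}]\ell_I$ for all $J'\subseteq[n]\setminus J$ of size $|I|$. Thus the event implies that the uniform $(k-D)\times(n-D)$ submatrix outside the rows $T$ and columns $J$ has permanental rank less than $k-D-u$. Appending two random rows then gives a square matrix of order $n-D$ with permanental rank at most $n-D-u$. By Corollary~\ref{cor:exp}(iii), this has probability $O(q^{-(1+c/3)n})$. A union bound over $T$ completes the proof.
\end{proof}

The next proof uses the identity $(e_a-e_b)^2=-2e_ae_b$ in a square-zero algebra. The corresponding $2\times2$ permanent is also what drives the classification, in \cite{GGK}, of hyperplanes on which the permanent vanishes.

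\begin{lemma}\label{lem:robust-extension}
There is $C=C(q)$ such that the following holds. If $t\ge1$ random columns are appended to a robust matrix $B$, then the result is null with probability at most $Ct^Cq^{-4t}$.
\end{lemma}
\begin{proof}
Let $X$ be the union of disjoint good sets $S_1,\dots,S_L$, so $|X|=D$. Being null is multilinear in the new columns, so by Lemma~\ref{lem:restrict} we may take them to be uniform in the coordinate subspace $\F_q^X$. Call a vector \emph{frequent} if it occurs at least $D$ times as a new column, and let $K\subseteq\F_q^X$ be the span of the frequent vectors. All but at most $Dq^D$ of the new columns lie in $K$. By a union bound over subspaces of codimension 4 and over the exceptional columns, $K$ has codimension at least 4 in $\F_q^X$ with probability at most
\[
q^{4D}(t+1)^{Dq^D}q^{-4(t-Dq^D)}\le Ct^Cq^{-4t},
\]
for a suitable $C$. It remains to show that if $K$ has codimension at most 3, then the extended matrix is not null.

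We now apply Fact~\ref{fact:product} to columns, which we multiply in $\F_q[e_1,\dots,e_k]/(e_1^2,\dots,e_k^2)$. The coordinate vectors $e_a$, for $a\in X$, lie in at most $q^3$ cosets of $K$. So we can group all but at most $q^3<L$ elements of $X$ into disjoint pairs $\{a,b\}$ with $e_a-e_b\in K$. The union $Y$ of these pairs contains some $S_i$, so $\ell_{[k]\setminus Y}\ne0$. That is, some $k-|Y|$ columns of $B$ have nonzero permanent on the rows outside $Y$. If $P$ is the product of these columns, then
\[
P\prod_{\{a,b\}}(e_a-e_b)^2=(-2)^{|Y|/2}P\prod_{a\in Y}e_a\ne0.
\]
Write each $e_a-e_b$ as a linear combination of frequent vectors, and expand. We find frequent vectors $v_1,\dots,v_{|Y|}$, not necessarily distinct, with $Pv_1\cdots v_{|Y|}\ne0$. As $|Y|\le D$, they can be represented by distinct new columns. This gives a $k\times k$ submatrix with nonzero permanent.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:many-columns}]
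Let $B$ consist of the first $n$ columns of a random $k\times(n+t)$ matrix $A$. If $A$ is null, then so is $B$. By Lemmas~\ref{lem:zero-row} and~\ref{lem:robust}, the outcomes in which $B$ has a zero row or is not robust contribute $O(q^{-n})$ to $N^*(k,n+t)$. By Lemma~\ref{lem:robust-extension}, the other outcomes contribute at most $Ct^Cq^{-4t}N^*(k,n)$.
\end{proof}

\section{Proof for general distributions}\label{sec:general}
We prove Theorem~\ref{thm:general} by comparing Fourier coefficients with those of a lazy matrix over a prime field. Comparison with a lazier distribution is a familiar tool in random matrix theory, used for example by Kahn, Koml\'os and Szemer\'edi~\cite{KKS}. We treat lazy matrices first.

\begin{lemma}\label{lem:lazy}
Fix an odd prime $p$ and $0<\alpha<1$. There is $\delta>0$ such that the following holds for large $n$. If $B\in\F_p^{n\times n}$ is $\alpha$-lazy and $\omega$ is a primitive $p$th root of unity, then $0\le\E\,\omega^{\per(B)}\le e^{-\delta n}$.
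\end{lemma}
\begin{proof}
Let $g\in\F_p^n$ be the vector of coefficients of $\per(B)$ as a linear function of the last row, and let $|g|$ be its number of nonzero entries. Averaging over the last row gives $\E\,\omega^{\per(B)}=\E(1-\alpha)^{|g|}$.

By Corollary~\ref{cor:exp}(i), $\Pr[g=0]=Z_{1,2}(n-2)\le e^{-\gamma n}$. Moreover, $\Pr[g=v]\le\Pr[g=0]$ for every $v\in\F_p^n$. Indeed, given rows $2,\dots,n-1$ and the active positions of the first row, $g$ is a linear image of a uniform vector. So for any $0<\varepsilon<1$,
\[
\E(1-\alpha)^{|g|}\le(1-\alpha)^{\varepsilon n}+\binom n{\lfloor\varepsilon n\rfloor}p^{\varepsilon n}e^{-\gamma n}.
\]
If $\varepsilon$ is small enough in terms of $p$ and $\gamma$, both terms are exponentially small.
\end{proof}

The assumptions on $\mu$ are used through the following lemma. Let $G$ be the additive subgroup of $R$ generated by the differences of elements in the support of $\mu$.

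\begin{lemma}\label{lem:generate}
In the setting of Theorem~\ref{thm:general}, for all large $n$, the products $d_1\cdots d_n$ with $d_1,\dots,d_n\in G$ generate $R$ as an additive group.
\end{lemma}
\begin{proof}
In case (b) we have $G=R$. In case (a), fix a nonzero $d\in G$, and let $V_n$ be the additive group generated by products of $n$ elements of $d^{-1}G$. Since $1\in d^{-1}G$, the groups $V_n$ increase with $n$, so they are eventually equal to some $\mathbb K\subseteq\F_q$. This is a subring containing 1, and hence a subfield. The support of $\mu$ lies in a translate of $G\subseteq d\mathbb K$, so $\mathbb K=\F_q$. Thus the products in question generate $d^nV_n=\F_q$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\xi$ have distribution $\mu$. An additive character $\psi$ of $R$ that is nontrivial on $G$ is not constant on the support of $\mu$, so $|\E\psi(\xi)|<1$. Choose $0<\alpha<1$ such that $|\E\psi(\xi)|\le1-\alpha$ for all such $\psi$. Let $\zeta$ be a random integer which is uniform on $\{0,\dots,|R|-1\}$ with probability $\alpha$, and is zero otherwise. For every additive character $\psi$ and every $d\in G$, we have
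\begin{equation}\label{eq:comparison}
|\E\psi(\xi)|\le\E\psi(\zeta d).
\end{equation}
Indeed, the right-hand side is 1 if $\psi(d)=1$, and is $1-\alpha$ otherwise.

Let $\chi$ be a nontrivial additive character of $R$, and let $n$ be large. By Lemma~\ref{lem:generate}, there are $d_1,\dots,d_n\in G$ with $\omega=\chi(d_1\cdots d_n)\ne1$. After replacing $d_1$ by an integer multiple, we may assume that $\omega$ has prime order $p$. This prime divides $|R|$, so it is odd.

Let $B$ be an $n\times n$ integer matrix whose entries are independent copies of $\zeta$. For $i=1,\dots,n$ in turn, replace the $i$th row of $A$ by $d_i$ times the $i$th row of $B$. When the other rows are fixed, $\chi(\per(\cdot))$ is a product of additive characters evaluated at the individual entries of row $i$. So by \eqref{eq:comparison}, the expectation of $\chi(\per(\cdot))$ after each replacement is real, and is at least the absolute value of the expectation before it. Hence
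\[
|\E\chi(\per(A))|\le\E\chi\big(d_1\cdots d_n\per(B)\big)=\E\,\omega^{\per(B)}.
\]
The reduction of $B$ modulo $p$ is $\alpha$-lazy, and there are only finitely many possibilities for $p$. So Lemma~\ref{lem:lazy} gives $|\E\chi(\per(A))|\le e^{-c_\mu n}$, with $c_\mu>0$ independent of $\chi$ and $n$. Finally, by Fourier inversion,
\[
\bigg|\Pr[\per(A)=z]-\frac1{|R|}\bigg|\le\frac1{|R|}\sum_{\chi\ne1}|\E\chi(\per(A))|\le e^{-c_\mu n}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} M.~V. Budrevich and A.~E. Guterman, \emph{Permanent has less zeros than determinant over finite fields}, Contemp. Math. \textbf{579} (2012), 33--42.

\bibitem{CRR} L.~S. Charlap, H.~D. Rees, and D.~P. Robbins, \emph{The asymptotic probability that a random biased matrix is invertible}, Discrete Math. \textbf{82} (1990), 153--163.

\bibitem{GGK} F.~Ghasemi, G.~Gross, and S.~Kopparty, \emph{Permanental rank versus determinantal rank of random matrices over finite fields}, ECCC report TR25-206 (2025), arXiv:2512.03221.

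\bibitem{HKS} Z.~Hunter, M.~Kwan, and L.~Sauermann, \emph{Permanents of random matrices over finite fields}, arXiv:2603.15856 (2026).

\bibitem{KK} J.~Kahn and J.~Koml\'os, \emph{Singularity probabilities for random matrices over finite fields}, Combin. Probab. Comput. \textbf{10} (2001), 137--157.

\bibitem{KKS} J.~Kahn, J.~Koml\'os, and E.~Szemer\'edi, \emph{On the probability that a random $\pm1$-matrix is singular}, J. Amer. Math. Soc. \textbf{8} (1995), 223--240.

\bibitem{Lov} S.~Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Anal. (2019), Paper No.~7.

\bibitem{Sch} D.~Scheinerman, \emph{Fast computation of permanents over $\F_3$ via $\F_2$ arithmetic}, preprint (2024).

\bibitem{SYZ} S.~Sun, Y.~Yang, and J.~Zeng, \emph{Asymptotic uniformity of permanents of random matrices over finite fields of odd characteristic}, arXiv:2608.06391 (2026).

\bibitem{Xie} Y.~Xie, \emph{Dimensions of permanental varieties in arbitrary size}, arXiv:2609.27320 (2026).

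\end{thebibliography}
\end{document}
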